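# Complex interpolation generates all additive quantum divergences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal rate at which copies of one tuple of positive definite density matrices can be converted exactly into copies of another by a quantum channel. The rate is an infimum of ratios of explicit single-copy divergences. These are obtained by complex interpolation, over the disc, of finitely many weighted Schatten norms (nine for pairs of states). It follows that every quantum divergence that is additive and satisfies data processing is a mixture of these divergences and their limits. This is the noncommutative version of the theorem of Mu, Pomatto, Strack and Tamuz. The α–z Rényi divergences, which come from the trace functions of Carlen, Frank and Lieb, form a two-parameter subfamily. We also construct an additive divergence that is monotone under channels but not under transposition.

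## 1. Introduction

Fix $k\ge2$. An *experiment* is a tuple $\rho=(\rho_1,\dots,\rho_k)$ of positive definite density matrices of a common finite size. Tensor products of experiments are taken entrywise. Write $\rho\succeq\sigma$ if one channel (a completely positive, trace preserving map) sends $\rho_j$ to $\sigma_j$ for every $j$. A *divergence* is a real function on experiments such that
$$D(\rho\otimes\sigma)=D(\rho)+D(\sigma),\qquad \rho\succeq\sigma\ \Longrightarrow\ D(\rho)\ge D(\sigma).$$
Comparison with the one-dimensional experiment shows that $D\geq0$. We answer two questions. What are all the divergences? And what is the exact conversion rate
$$R(\rho\to\sigma)=\sup\{m/n:\ \rho^{\otimes n}\succeq\sigma^{\otimes m}\}\,?$$

### Previous results

Carlen, Frank and Lieb [5] studied the convexity of $\operatorname{Tr}(A^{q/2}B^pA^{q/2})^s$. Their motivation was to decide which of the α–z Rényi entropies of Audenaert and Datta [2] are divergences. Zhang [22] settled that question.

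For commuting states both of our questions are solved. Mu, Pomatto, Strack and Tamuz [15] showed for $k=2$ that Rényi divergences govern large-sample conversion and generate all divergences. Farooq, Fritz, Haapasalo and Tomamichel [8] treated conversion for general $k$.

For noncommuting states, Fritz's Vergleichsstellensatz [10] reduces conversion to an abstract spectrum of monotones. Haapasalo [11] showed that every divergence is a barycentre over that spectrum. The spectrum itself was not identified. Explicit answers are known in two special cases:

- pairs of classical–quantum states with pure components, by Verhagen, Tomamichel and Haapasalo [20];
- a commuting source pair and an arbitrary target pair, by Rubboli [17].

The general problem is recorded as open in [11, 17, 19].

### Results

Let $\rho$ be an experiment on $\mathbb C^d$ and put $\rho_0=I$. For $i,j\in\{0,\dots,k\}$ and $X\in M_d$ define
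$$\|X\|_{(i,j)}=\|\rho_i^{-1/2}X\rho_j^{-1/2}\|_{r}.$$
Here the Schatten exponent $r$ is $1$, $2$ or $\infty$ according as two, one or none of the indices $i,j$ equal $0$.

A *colouring* is a map $c$ from the unit circle $\mathbb T$ to $\{0,\dots,k\}^2$ that is constant on each arc of some finite partition. Its interpolation norm is
$$\|X\|_{c}=\|X\|_{c,\rho}=\inf\Big\{\operatorname*{ess\,sup}_{\zeta\in\mathbb T}\|f(\zeta)\|_{c(\zeta)}:\ f\in H^\infty(M_d),\ f(0)=X\Big\},$$
where $H^\infty(M_d)$ is the space of bounded analytic matrix functions on the unit disc. The *interpolation divergences* are
$$D_{c,j}(\rho)=\log\|\rho_j\|_c\quad(1\le j\le k),\qquad D_{c,0}(\rho)=\log\min_{\operatorname{Tr}X=1}\|X\|_c .$$

**Theorem A (conversion rate).** *Each $D_{c,j}$ is a divergence. For all experiments $\rho$ and $\sigma$,*
$$R(\rho\to\sigma)=\inf\left\{\frac{D_{c,j}(\rho)}{D_{c,j}(\sigma)}:\ c\text{ a colouring},\ 0\le j\le k,\ D_{c,j}(\sigma)>0\right\},$$
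*with $\inf\emptyset=\infty$.*

For $k=2$ with $\rho_2,\sigma_2$ Gibbs states, this is the exact conversion rate between arbitrary full-rank states under Gibbs-preserving channels.

Fix an experiment $u$ with pairwise distinct entries. Let $\mathcal D$ be the closure, under pointwise convergence, of the functions $D_{c,j}/D_{c,j}(u)$ with $D_{c,j}(u)>0$.

**Theorem B (classification).** *The set $\mathcal D$ is compact. A function $D$ is a divergence if and only if*
$$D(\rho)=\int_{\mathcal D}\Delta(\rho)\,d\mu(\Delta)$$
*for a finite positive Radon measure $\mu$ on $\mathcal D$. Moreover, if $\Delta(\rho)>\Delta(\sigma)$ for all $\Delta\in\mathcal D$, then $\rho^{\otimes n}\succeq\sigma^{\otimes n}$ for all large $n$.*

**Theorem C (transposition).** *For $k=2$ there are a divergence $\Delta$ and an experiment $\rho$ on $\mathbb C^3$ such that $\Delta(\rho)\ne\Delta(\rho^T)$, where $\rho^T=(\rho_1^T,\rho_2^T)$. For this experiment,*
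$$R(\rho\to\rho^T)=R(\rho^T\to\rho)<1.$$

The α–z, geometric, Umegaki and Belavkin–Staszewski divergences are all invariant under transposition. By Theorem C, no family with that invariance could serve in Theorem A or B. Theorem C also gives a divergence that satisfies data processing for channels but not for positive trace preserving maps. Jenčová and van Luijk [13] note that no such example was known.

All results concern positive definite matrices of finite size, so the singular states of [20] are not covered. We do not claim that $\mathcal D$ is minimal or that $\mu$ is unique.

### Method

Suppose that $D_{c,j}(\rho)\ge D_{c,j}(\sigma)$ for all $c$ and $j$. We construct a conversion in three steps.

1. The inequalities bound a function on a polynomial hull. This gives an exact conversion by a map of subexponential size that need not be positive (§4).
2. From it we build a completely positive map with exponentially small error (§§5–6).
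3. An algebraic identity combines the two maps into one that is both exact and completely positive (§7).

Proving monotonicity by interpolation goes back to Uhlmann [18] and Kosaki [14], and for Rényi divergences to Beigi [3]. Interpolation of families of norms is due to Coifman, Cwikel, Rochberg, Sagher and Weiss [7]. The tensor-power characterization of two-variable geometric means in [9] suggested looking for a hull.

Besides textbook facts we use the following three results. Integrals over $\mathbb T$ are with respect to normalized arc length.

**(P)** (Poletsky [16].) If $\varphi:\mathbb C^n\to[0,\infty)$ is upper semicontinuous, then $Z\mapsto\inf_f\int_{\mathbb T}\varphi\circ f$ is plurisubharmonic. The infimum is over maps $f$ holomorphic near the closed disc with $f(0)=Z$.

**(H)** ([12, Theorem 4.3.4].) A plurisubharmonic function on $\mathbb C^n$ has the same supremum on a compact set $K$ as on its polynomial hull
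$$\widehat K=\{Z:\ |P(Z)|\le\textstyle\sup_K|P|\text{ for all polynomials }P\}.$$

**(WM)** (Wiener–Masani [21].) Let $A$ be a measurable positive definite matrix function on $\mathbb T$, with $A$ and $A^{-1}$ bounded. Then $A=\alpha\alpha^*=\beta^*\beta$ almost everywhere, for some $\alpha,\beta$ with $\alpha^{\pm1},\beta^{\pm1}\in H^\infty$.

**Notation.** The set of all $d\times d$ density matrices, or *states*, is $\mathcal S_d$. The operator norm is $\|\cdot\|$, and CP means completely positive. Dual norms refer to the bilinear pairing $\langle X,Y\rangle=\operatorname{Tr}XY^T$.

For numbers or positive matrices, $a_N\lesssim b_N$ means $a_N\le e^{o(N)}b_N$. *Exponentially small* means $O(e^{-\gamma N})$ for some $\gamma>0$. These bounds are uniform in the free variables, but may depend on anything fixed before $N$.

## 2. The interpolation divergences

The first lemma is a finite-dimensional case of the duality theorem of [7]. It holds for any piecewise constant family of norms.

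**Lemma 2.1.** *The dual norm of $\|\cdot\|_c$ is*
$$\|Y\|_c^*=\inf\Big\{\operatorname*{ess\,sup}_\zeta\|g(\zeta)\|^*_{c(\zeta)}:\ g\in H^\infty(M_d),\ g(0)=Y\Big\}.$$
*Here and in the definition of $\|\cdot\|_c$, the essential supremum may be replaced by the $L^1$ or the $L^2$ mean.*

*Proof.* Given $f$, let $\phi$ be a scalar outer function with $|\phi(\zeta)|=\|f(\zeta)\|_{c(\zeta)}+\varepsilon$. The function $\phi(0)f/\phi$ has the same value at $0$ as $f$. Its boundary norms are at most $|\phi(0)|\le\int\|f\|_{c(\zeta)}+\varepsilon$. The same argument applies to $g$. This proves the last assertion.

The inequality "$\le$" follows from $\langle f(0),g(0)\rangle=\int\langle f,g\rangle$.

Conversely, let $\|Y\|_c^*=1$. Then $|\langle f(0),Y\rangle|\le\int\|f\|_{c(\zeta)}$ for all $f\in H^\infty$. By Hahn–Banach there is $g\in L^\infty$ with $\|g(\zeta)\|^*_{c(\zeta)}\le1$ and $\int\langle f,g\rangle=\langle f(0),Y\rangle$ for all such $f$. Taking $f=\zeta^nX$ shows that $g\in H^\infty$ and $g(0)=Y$. ∎

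Note that $D_{c,0}=-\log\|I\|_c^*$. Put $\Sigma_0(\rho)=\mathcal S_d$ and $\Sigma_j(\rho)=\{\rho_j\}$ for $j\ge1$. By Hölder's inequality and polar decomposition, the unit ball of $\|\cdot\|_{(i,j)}$ is
$$\{A^{1/2}CB^{1/2}:\ A\in\Sigma_i(\rho),\ B\in\Sigma_j(\rho),\ \|C\|\le1\}.\tag{2.1}$$

**Proposition 2.2.** *Each $D_{c,j}$ is a divergence.*

*Proof.* A matrix $X$ has the form $A^{1/2}CB^{1/2}$ with $\|C\|\le1$ exactly when $\begin{pmatrix}A&X\\X^*&B\end{pmatrix}\ge0$. So a channel taking $\rho$ to $\sigma$ contracts every norm $\|\cdot\|_{(i,j)}$, and hence contracts $\|\cdot\|_c$. It also preserves the trace. This gives monotonicity.

The norms $\|\cdot\|_{(i,j)}$ and their duals are weighted Schatten norms, so they are multiplicative on tensor products. Tensoring analytic functions and using Lemma 2.1 gives
$$\|X\otimes X'\|_c\le\|X\|_c\|X'\|_c,\qquad \|Y\otimes Y'\|^*_c\le\|Y\|^*_c\|Y'\|^*_c .$$
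Pairing with products of norming elements shows that both are equalities. This gives additivity. ∎

**Example 2.3 (the Carlen–Frank–Lieb functions).** Let $c=(c',c'')$. Suppose that $c'=1$ on a set of measure $a$, that $c''=2$ on a set of measure $b$, and that each is $0$ elsewhere. Then
$$\|X\|_c=\|\rho_1^{-a/2}X\rho_2^{-b/2}\|_r,\qquad 1/r=1-(a+b)/2.\tag{2.2}$$

To see this, let $h_1,h_2$ be the Herglotz integrals of the indicator functions of the two sets, and put $h=1-(h_1+h_2)/2$. The map $f\mapsto\rho_1^{-h_1/2}f\rho_2^{-h_2/2}$ is a bijection of $H^\infty$. It turns the boundary norms into unweighted Schatten norms with exponent $1/\operatorname{Re}h$. For those norms, if $X=U|X|$ and $\|X\|_r=1$, the function $U|X|^{rh}$ gives "$\le$". The same argument for the dual norms gives "$\ge$". The cases $r=1,\infty$ are immediate.

Write $\Psi_{p,q}=\operatorname{Tr}(\rho_2^{q/2}\rho_1^p\rho_2^{q/2})^{1/(p+q)}$. For $p+q>0$, (2.2) gives
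$$D_{c,0}=-\tfrac{p+q}2\log\Psi_{p,q}\quad\text{with }(p,q)=(a,b)\in[0,1]^2,$$
$$D_{c,1}=\tfrac{p+q}2\log\Psi_{p,q}\quad\text{with }(p,q)=(2-a,-b)\in[1,2]\times[-1,0].$$
These are the concavity and convexity regions of [5, 22] at $s=1/(p+q)$. A general colouring lets all the weights act on the same side of $X$.

## 3. Preliminaries

Sections 3–7 prove the following statement.

**Theorem 3.1.** *If $D_{c,j}(\rho)\ge D_{c,j}(\sigma)$ for all $c$ and $j$, then $R(\rho\to\sigma)\ge1$.*

Suppose $\rho_i=\rho_j$ with $i\ne j$. The hypothesis for the constant colouring $(i,i)$ gives $\sigma_j\le\sigma_i$, so $\sigma_j=\sigma_i$. We may then delete the index $j$. If only one index remains, the claim is trivial.

So we fix $\rho$ on $\mathbb C^d$ and $\sigma$ on $\mathbb C^{d'}$ satisfying the hypothesis, and we assume that **the $\rho_j$ are pairwise distinct**.

### Symmetric operators

We recall the de Finetti estimates of [6]. Call an element of $M_d^{\otimes N}$ *symmetric* if it commutes with all permutations of the factors of $(\mathbb C^d)^{\otimes N}$. The symmetric elements form the algebra $\mathrm{Sym}^N(M_d)$, of dimension $r_N\le(N+1)^{d^2}$. It is spanned by the $x^{\otimes N}$ with $x\in\mathcal S_d$, and also by the $U^{\otimes N}$ with $U$ unitary.

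Let $a$ be uniformly distributed on the Hilbert–Schmidt unit sphere of $M_d$, and let $\nu$ be the law of $aa^*$. Put
$$\Xi=\int x^{\otimes N}d\nu(x).$$
This matrix is positive definite. It commutes with every $U^{\otimes N}$, hence with every symmetric operator.

The average of the rank-one projections onto the vectors $a^{\otimes N}$ is $r_N^{-1}$ times the projection onto $\mathrm{Sym}^N(M_d)$. Apply this to the vector $\tau^{1/2}$, and to left multiplication by $B$. We obtain
$$\tau\le r_N\,\Xi\qquad\text{for every symmetric state }\tau,\tag{3.1}$$
$$\|B\|\le r_N^2\sup_{\|x\|_1\le1}|\operatorname{Tr}Bx^{\otimes N}|\qquad\text{for every symmetric }B.\tag{3.2}$$
Further, if $B\ge0$ is symmetric and $\omega>0$, then
$$\operatorname{Tr}By^{\otimes N}\le(\operatorname{Tr}\omega y)^N\ \text{ for all }y\ge0\quad\Longrightarrow\quad B\le r_N\,\omega^{\otimes N}.\tag{3.3}$$
For $\omega=I$, this follows from (3.1) applied to the normalized top spectral projection of $B$. The general case follows by conjugation.

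### Symbols

A *map of type $(n,m)$* is a Hermiticity-preserving linear map $M_d^{\otimes n}\to M_{d'}^{\otimes m}$. We write $\Phi\le\Psi$ if $\Psi-\Phi$ is CP. If $\pm\Lambda\le\Theta$ and $\pm\Lambda'\le\Theta'$, then $\pm\Lambda\otimes\Lambda'\le\Theta\otimes\Theta'$.

Define compact sets
$$S_0=\{(x,I):x\in\mathcal S_d\},\qquad S_j=\{(\rho_j,y):\ y\in M_{d'},\ y\ge0,\ \langle\sigma_j,y\rangle=1\},\qquad S=\bigcup_{j=0}^kS_j.$$
The sets $S_1,\dots,S_k$ are disjoint, and $S_j$ meets $S_0$ only at $(\rho_j,I)$.

The *symbol* of a map $\Phi$ of type $(n,m)$ is the real function
$$\widehat\Phi(x,y)=\langle\Phi(x^{\otimes n}),y^{\otimes m}\rangle,\qquad(x,y)\in S.$$
It is linear in $\Phi$, multiplicative under tensor products, and nonnegative if $\Phi$ is CP.

**Lemma 3.2.** *If a CP map of type $(n,m)$ has symbol identically $1$, then $\rho^{\otimes n}\succeq\sigma^{\otimes m}$.*

*Proof.* Average the map over permutations of the inputs and, independently, over permutations of the outputs. The resulting CP map $\Phi$ has the same symbol, and $\Phi^*(I)$ and $\Phi(\rho_j^{\otimes n})$ are symmetric. A symmetric operator is determined by its pairings with tensor powers of positive matrices. So $\Phi^*(I)=I$ and $\Phi(\rho_j^{\otimes n})=\sigma_j^{\otimes m}$. ∎

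The next lemma gives exact conversions at a poor rate. It uses only that the $\rho_j$ are distinct.

**Lemma 3.3.** *For each $\beta\in(0,1)$ there is an integer $L$ with the following property. If $m\ge1$ and $\tau_1,\dots,\tau_k$ are states of a common size with $\tau_j\ge\beta^mI$, then some channel with positive definite Choi matrix sends $\rho_j^{\otimes Lm}$ to $\tau_j$ for all $j$.*

*Proof.* Repeating an informationally complete measurement on $n$ copies gives a POVM $(M_j)_{j=1}^k$ that identifies $j$ with error exponentially small in $n$. Put $P_{ij}=\operatorname{Tr}\rho_i^{\otimes n}M_j$. For $n=Lm$ with $L$ large, every row of $P^{-1}-I$ has $\ell^1$ norm less than $\beta^m$. The rows of $P^{-1}$ sum to $1$. Hence the matrices $\tau_j'=\sum_i(P^{-1})_{ji}\tau_i$ are positive definite states. The channel $X\mapsto\sum_j\operatorname{Tr}(M_jX)\tau_j'$ has the required properties. ∎

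## 4. An exact conversion without positivity

Identify $(x,y)\in S$ with $x\otimes y\in\mathbb M:=M_d\otimes M_{d'}$. Define the compact set
$$K=\{A^{1/2}CB^{1/2}:\ A,B\in S,\ C\in\mathbb M,\ \|C\|\le1\}.$$

**Lemma 4.1.** *If $X\otimes Y\in\widehat K$ and $\eta>0$, there is a colouring $c$ with $\|X\|_{c,\rho}\,\|Y\|^*_{c,\sigma}<1+\eta$.*

*Proof.* Let $\varphi(Z)=\inf\|A^{-1/2}ZB^{-1/2}\|$, where $A,B$ range over the invertible elements of $S$. This function is upper semicontinuous.

Each $S_i$ is convex and contains an invertible element. So for $A\in S$ and $0<t<1$ there is an invertible $A'\in S$ with $A'\ge(1-t)A$. Hence $\varphi\le1$ on $K$.

By (P) and (H) there is an analytic disc $f$ with $f(0)=X\otimes Y$ and $\int\varphi\circ f<1+\eta$. The infimum defining $\varphi$ may be taken over a countable dense set of pairs. By monotone convergence, finitely many pairs already give an integral below $1+\eta$. By uniform continuity of $f$, there are therefore piecewise constant, invertible, $S$-valued functions $A=x\otimes y$ and $B=x'\otimes y'$ on $\mathbb T$ with
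$$\int\|A^{-1/2}fB^{-1/2}\|<1+\eta .$$
Choose a colouring $c(\zeta)=(i,j)$ with $A(\zeta)\in S_i$ and $B(\zeta)\in S_j$.

By (WM), write
$$x=\alpha_1\alpha_1^*,\qquad y=\alpha_2\alpha_2^*,\qquad x'=\beta_1^*\beta_1,\qquad y'=\beta_2^*\beta_2 .$$
Put $C_1=\alpha_1(0)^{-1}X\beta_1(0)^{-1}$ and $C_2=\alpha_2(0)^{-1}Y\beta_2(0)^{-1}$. The bounded analytic function $(\alpha_1\otimes\alpha_2)^{-1}f\,(\beta_1\otimes\beta_2)^{-1}$ has boundary norm $\|A^{-1/2}fB^{-1/2}\|$. Its value at $0$ is $C_1\otimes C_2$. Thus $\|C_1\|\|C_2\|<1+\eta$.

The function $\alpha_1C_1\beta_1$ equals $X$ at $0$. On the boundary it has the form $x^{1/2}Cx'^{1/2}$ with $\|C\|=\|C_1\|$, $x\in\Sigma_i(\rho)$ and $x'\in\Sigma_j(\rho)$. By (2.1), $\|X\|_{c,\rho}\le\|C_1\|$.

Similarly, $\alpha_2C_2\beta_2$ equals $Y$ at $0$ and has boundary values $y^{1/2}Cy'^{1/2}$ with $\|C\|=\|C_2\|$. Let $v\in\Sigma_i(\sigma)$, $v'\in\Sigma_j(\sigma)$ and $\|C'\|\le1$. Hölder's inequality gives
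$$|\langle v^{1/2}C'v'^{1/2},\,y^{1/2}Cy'^{1/2}\rangle|\le\|C\|\,\langle v,y\rangle^{1/2}\langle v',y'\rangle^{1/2}=\|C_2\|.$$
By (2.1) and Lemma 2.1, $\|Y\|^*_{c,\sigma}\le\|C_2\|$. ∎

**Proposition 4.2.** *For $N\ge k$ there are maps $\Lambda_N,\Theta_N$ of type $(N,N)$ with*
$$\widehat\Lambda_N=1,\qquad\pm\Lambda_N\le\Theta_N,\qquad\Theta_N^*(I)\lesssim I,\qquad\Theta_N(\rho_j^{\otimes N})\lesssim\sigma_j^{\otimes N}\quad(1\le j\le k).$$
*In particular, $\Theta_N$ is CP and $1\le\widehat\Theta_N\lesssim1$.*

*Proof.* **Step 1: a bound on the hull.** Let $W\subset\mathbb M$ be the union of the subspaces $M_d\otimes I$ and $\rho_j\otimes M_{d'}$, $1\le j\le k$. Define $\ell$ on $W$ by
$$\ell(X\otimes I)=\operatorname{Tr}X,\qquad\ell(\rho_j\otimes Y)=\langle\sigma_j,Y\rangle.$$
These definitions agree on the intersections. For every colouring $c$, the hypothesis of Theorem 3.1 gives
$$|\operatorname{Tr}X|\le\|X\|_{c,\rho}\|I\|^*_{c,\rho}\le\|X\|_{c,\rho}\|I\|^*_{c,\sigma},$$
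$$|\langle\sigma_j,Y\rangle|\le\|\sigma_j\|_{c,\sigma}\|Y\|^*_{c,\sigma}\le\|\rho_j\|_{c,\rho}\|Y\|^*_{c,\sigma}.$$
By Lemma 4.1, $|\ell|\le1$ on $\widehat K\cap W$.

**Step 2: polynomial extension.** The $\rho_j$ are pairwise non-proportional, so the $\rho_j^{\otimes N}$ are linearly independent for $N\ge k$. Hence some trace preserving linear map $\Gamma$ sends each $\rho_j^{\otimes N}$ to $\sigma_j^{\otimes N}$. Evaluate the linear functional $X\otimes Y\mapsto\langle\Gamma(X),Y\rangle$ at $Z^{\otimes N}$. This gives a polynomial $q_N(Z)$ on $\mathbb M$ that equals $\ell^N$ on $W$.

On polynomials, consider the submultiplicative seminorm
$$|P|_W=\inf\{\textstyle\sup_K|P'|:\ P'\text{ a polynomial},\ P'=P\text{ on }W\}.$$
Since $S\subset K\cap W$, we have $|1|_W=1$. Dividing by the null ideal and completing gives a commutative unital Banach algebra.

A character of this algebra is evaluation at a point $Z$ satisfying $|P(Z)|\le|P|_W$ for all $P$. Such a point lies in $\widehat K$. It also lies in $W$, because $W$ is a common zero set of polynomials. By Step 1 and Gelfand's spectral radius formula,
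$$\lim_n|q_k^n|_W^{1/n}\le1.$$

Write $N=nk+l$ with $k\le l<2k$ and consider $q_k^nq_l$. We obtain polynomials $P_N$ with
$$P_N=\ell^N\text{ on }W,\qquad\sup_K|P_N|\lesssim1 .$$
Both $K$ and $W$ are invariant under adjoints and under multiplication by phases. We may therefore replace $P_N$ by its homogeneous part of degree $N$, and then average it with $\overline{P_N(Z^*)}$. After this, $P_N(Z)=\operatorname{Tr}JZ^{\otimes N}$ for a Hermitian $J\in\mathrm{Sym}^N(\mathbb M)$.

Define $\Lambda_N$ by $\langle\Lambda_N(X),Y\rangle=\operatorname{Tr}J(X\otimes Y)$. Its Choi matrix is $J^T$, and its symbol is $1$.

**Step 3: a positive majorant.** Let $r=\dim\mathrm{Sym}^N(\mathbb M)$, $b_N=\sup_K|P_N|$ and $\mathcal K=\{a\in\mathbb M:aa^*\in S\}$. The vectors $a^{\otimes N}$ with $a\in\mathcal K$ span $\mathrm{Sym}^N(\mathbb M)$. Indeed, $\mathcal K$ contains $A^{1/2}U$ for some invertible $A$ and all unitary $U$.

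Choose $a_1,\dots,a_r\in\mathcal K$ maximizing $|\det(a_1^{\otimes N},\dots,a_r^{\otimes N})|$. Let $\xi_i$ be the coordinate functionals of this basis. By Cramer's rule, $|\xi_i(a^{\otimes N})|\le1$ for $a\in\mathcal K$. Since $a_ia_j^*\in K$, every $v\in\mathrm{Sym}^N(\mathbb M)$ satisfies
$$|\operatorname{Tr}v^*Jv|\le b_N\Big(\sum_i|\xi_i(v)|\Big)^2\le rb_N\sum_i|\xi_i(v)|^2 .$$

Replace $v$ by $vU^{\otimes N}$ and average over unitary $U\in\mathbb M$. The left side is unchanged. The right side becomes the quadratic form of an operator that commutes with all right multiplications on the algebra $\mathrm{Sym}^N(\mathbb M)$. Such an operator is left multiplication by some $J'\in\mathrm{Sym}^N(\mathbb M)$.

Thus $J'\ge\pm J$, and $\operatorname{Tr}J'A^{\otimes N}\le r^2b_N$ for all $A\in S$. Let $\Theta_N$ be the map with Choi matrix $J'^T$. The required bounds follow from (3.3). ∎

## 5. A reset lemma

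We need maps that send $x^{\otimes N}$ to $\omega^{\otimes N}$ for all $x$ near $\omega$, yet disturb other product states very little on the exponential scale. We obtain them by projecting the Kraus operators of a replacement map onto small representations of the unitary group. The concentration estimate used is in the spirit of Keyl–Werner spectrum estimation [4].

**Lemma 5.1.** *Let $\omega\in\mathcal S_d$ and $0<\kappa<1$. There are CP maps $\mathcal R_N$ on $M_d^{\otimes N}$ with the following properties.*

1. *$\|\mathcal R_N(x^{\otimes N})-\omega^{\otimes N}\|_1$ is exponentially small for $x$ in a fixed neighbourhood of $\omega$ in $\mathcal S_d$.*
2. *$\operatorname{Tr}\mathcal R_N(x^{\otimes N})\lesssim1$ for $x\in\mathcal S_d$.*
3. *If $\omega>0$, then $\mathcal R_N(\omega^{\otimes N})\lesssim\omega^{\otimes N}$.*
4. *For every $B>0$, both $\mathcal R_N(B^{\otimes N})$ and $\mathcal R_N^*(B^{\otimes N})$ are $\lesssim(1+\kappa\|B^{-1}\|\operatorname{Tr}B)^NB^{\otimes N}$.*

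*Proof.* **Construction.** Put $t=\kappa/2$. Choose $\theta>0$ so small that
$$t^{-d\theta}(v+t)\le v+\kappa\qquad\text{for }0\le v\le1.$$

Regard $M_d^{\otimes N}$ as a Hilbert space with the Hilbert–Schmidt inner product. Let $\mathsf L_A$ and $\mathsf R_A$ denote left and right multiplication by $A$. The group $GL_d$ acts by $\mathrm{Ad}(g)=(\mathsf L_g\mathsf R_{g^{-1}})^{\otimes N}$.

Let $\Pi$ be the orthogonal projection onto the sum of those irreducible $U(d)$-subrepresentations all of whose weights $\lambda\in\mathbb Z^d$ satisfy $\max_i|\lambda_i|\le\theta N$. It is a sum of isotypic projections. So it commutes with $\mathrm{Ad}(GL_d)$, with $\mathsf L_\Xi$ and $\mathsf R_\Xi$, and with left and right multiplication by permutations.

Set
$$V=\{z\in\mathcal S_d:\|z-\omega\|\le\theta/2\},\qquad M=\Xi^{-1}\int_Vz^{\otimes N}d\nu(z),\qquad\Gamma=\mathsf L_{\omega^{\otimes N}}\mathsf R_M .$$
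Then $0\le M\le I$ and $\Gamma\ge0$. Write $\Gamma=\sum_a|K_a)(K_a|$ as a sum of positive rank-one operators, with $K_a\in M_d^{\otimes N}$. Then
$$\sum_aK_aXK_a^*=\operatorname{Tr}(MX)\,\omega^{\otimes N}.$$
Define $\mathcal R_N(X)=\sum_a(\Pi K_a)X(\Pi K_a)^*$. Equivalently,
$$\operatorname{Tr}Y\mathcal R_N(X)=\operatorname{Tr}[\Pi\Gamma\Pi\,\mathsf L_Y\mathsf R_X].\tag{5.1}$$
The operator $\Pi\Gamma\Pi$ commutes with multiplication by permutations on either side. So all values of $\mathcal R_N$ and $\mathcal R_N^*$ are symmetric.

We also use the following consequence of (3.1):
$$x^{\otimes N}\le r_N(\operatorname{Tr}xy)^N(y^{-1})^{\otimes N}\,\Xi\qquad(x\ge0,\ y>0).\tag{5.2}$$

**Property 2.** By (3.1) and (5.1),
$$\operatorname{Tr}\mathcal R_N(x^{\otimes N})\le r_N\operatorname{Tr}[\Pi\Gamma\Pi\,\mathsf R_\Xi]\le r_N\operatorname{Tr}[\Gamma\mathsf R_\Xi]=r_N\operatorname{Tr}M\Xi\le r_N .$$

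**Property 3.** Let $y\ge0$ with $\operatorname{Tr}y\omega=1$. The positive operator $\mathsf L_\Xi\mathrm{Ad}(\omega^{-1})$ commutes with $\Pi$. By (5.1) and (5.2),
$$\operatorname{Tr}y^{\otimes N}\mathcal R_N(\omega^{\otimes N})\le r_N\operatorname{Tr}[\Gamma\,\mathsf L_\Xi\mathrm{Ad}(\omega^{-1})]=r_N\operatorname{Tr}M\omega^{\otimes N}\le r_N .$$
Now apply (3.3).

**Property 4.** Let $x,y\in\mathcal S_d$ and put $y_t=y+tI$. The spectrum of $y_t$ lies in $[t,1/t]$. By the restriction on weights, $\mathrm{Ad}(y_t)\Pi\le t^{-d\theta N}$. Using $y\le y_t$, (5.1) and (5.2), we get
$$\operatorname{Tr}y^{\otimes N}\mathcal R_N(x^{\otimes N})\le r_N(\operatorname{Tr}xy_t)^N\operatorname{Tr}[\Pi\Gamma\Pi\,\mathrm{Ad}(y_t)\mathsf R_\Xi]\le r_N(\operatorname{Tr}xy+\kappa)^N .$$
For general $x,y\ge0$ the bound becomes $r_N(\operatorname{Tr}xy+\kappa\operatorname{Tr}x\operatorname{Tr}y)^N$. Take $x=B$ or $y=B$. Then use $\operatorname{Tr}z\le\|B^{-1}\|\operatorname{Tr}Bz$ for $z\ge0$, and apply (3.3).

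**Property 1.** We first show that $M$ accepts states near $\omega$. Since $\Xi$ commutes with $x^{\otimes N}$, (3.1) gives $\Xi^{-1/2}x^{\otimes N}\le r_N^{1/2}(x^{1/2})^{\otimes N}$ for all states $x$. Hence
$$\operatorname{Tr}(I-M)x^{\otimes N}=\int_{\mathcal S_d\setminus V}\operatorname{Tr}[\Xi^{-1}z^{\otimes N}x^{\otimes N}]\,d\nu(z)\le r_N\int_{\mathcal S_d\setminus V}(\operatorname{Tr}z^{1/2}x^{1/2})^N\,d\nu(z).$$
We have $\operatorname{Tr}z^{1/2}x^{1/2}=1-\frac12\|z^{1/2}-x^{1/2}\|_2^2$. So this bound is exponentially small for $\|x-\omega\|\le\theta/4$.

It remains to bound the effect of $\Pi$. By Cauchy–Schwarz,
$$\|\mathcal R_N(x^{\otimes N})-\operatorname{Tr}(Mx^{\otimes N})\,\omega^{\otimes N}\|_1\le2\sqrt\varepsilon+\varepsilon,\qquad\varepsilon=\sum_a\big\|((1-\Pi)K_a)(x^{1/2})^{\otimes N}\big\|_2^2 .$$
By (3.1), and because $\mathsf R_\Xi$ commutes with $\Pi$,
$$\varepsilon\le r_N\operatorname{Tr}[(1-\Pi)\Gamma\mathsf R_\Xi]=r_N\int_V\operatorname{Tr}[(1-\Pi)(\mathsf L_\omega\mathsf R_z)^{\otimes N}]\,d\nu(z).\tag{5.3}$$

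For a rank-one projection $p\in M_d$, let $G_p$ be the sum of $\mathsf L_p-\mathsf R_p$ over the $N$ factors. It generates the one-parameter group $\mathrm{Ad}(e^{isp})$. Let $Q_p$ be its spectral projection for $\{|G_p|>\theta N\}$. This projection preserves every subrepresentation.

The weights of a representation are invariant under permutation of coordinates. So $Q_p$ is nonzero on every irreducible subrepresentation of $\ker\Pi$. By Weyl's dimension formula, each of these has dimension at most $(2N+1)^{d^2}$. Schur's lemma therefore gives
$$1-\Pi\le(2N+1)^{d^2}\int Q_p\,dp ,$$
where $dp$ is the unitarily invariant probability measure.

In the product state $(\mathsf L_\omega\mathsf R_z)^{\otimes N}$, the observable $G_p$ is a sum of $N$ independent variables with values in $[-1,1]$. Each has mean $\operatorname{Tr}p(\omega-z)$, which has modulus at most $\theta/2$ for $z\in V$. By Hoeffding's inequality, $Q_p$ has expectation at most $2e^{-\theta^2N/8}$. So (5.3) is exponentially small. ∎

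## 6. An approximate conversion with positivity

We first make the symbol nearly $1$ near a single point of $S$.

**Lemma 6.1.** *Let $s\in S$ and $\kappa>0$. There are CP maps $\Phi^s_N$ of type $(N,N)$ such that:*

*(a) $|\widehat\Phi^s_N-1|$ is exponentially small on a fixed neighbourhood of $s$ in $S$;*

*(b) $\widehat\Phi^s_N\lesssim1$ on each $S_i$ that contains $s$;*

*(c) $\widehat\Phi^s_N\lesssim e^{\kappa N}$ on all of $S$.*

*Proof.* Write $s=(x_0,y_0)$. We define an input map $\mathcal A$ and an output map $\mathcal B$.

- If $s\in S_0$, let $\mathcal A$ be the map of Lemma 5.1 for the state $x_0$. Otherwise let $\mathcal A=\mathrm{id}$.
- If $s\in S_j$ with $j\ge1$, put $\tau=\sigma_j^T$ and $G(Y)=(\tau^{1/2})^{\otimes N}Y(\tau^{1/2})^{\otimes N}$. Let $\mathcal B=G^{-1}\mathcal R'_NG$, where $\mathcal R'_N$ is the map of Lemma 5.1 for the state $\tau^{1/2}y_0\tau^{1/2}$. If there is no such $j$, let $\mathcal B=\mathrm{id}$.

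By property 4 we may take the parameter in Lemma 5.1 so small that, for all $i\ge1$,
$$\mathcal A(\rho_i^{\otimes N})\lesssim e^{\kappa N/2}\rho_i^{\otimes N},\qquad\mathcal B^*((\sigma_i^T)^{\otimes N})\lesssim e^{\kappa N/2}(\sigma_i^T)^{\otimes N},\qquad\mathcal B(I)\lesssim e^{\kappa N/2}I.\tag{6.1}$$

Write $[X,Y]=\langle\Theta_N(X),Y\rangle$. This form is nonnegative for $X,Y\ge0$. By Proposition 4.2,
$$[X,I]\lesssim\operatorname{Tr}X,\qquad[\rho_i^{\otimes N},Y]\lesssim\langle\sigma_i^{\otimes N},Y\rangle\qquad(X,Y\ge0).\tag{6.2}$$
Define a CP map $\Phi_N^s$ by
$$\langle\Phi_N^s(X),Y\rangle=\frac{[\mathcal AX,\mathcal BY]}{[x_0^{\otimes N},y_0^{\otimes N}]}.$$
The denominator is $\widehat\Theta_N(s)\ge1$. Statement (c) follows from (6.1), (6.2) and property 2.

A small neighbourhood of $s$ meets only those $S_i$ that contain $s$. So it suffices to prove (a) and (b) on each of these.

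*On $S_0$, when $s\in S_0$.* Here $y_0=I$. We have $\mathcal B(I)\lesssim I$, either trivially or by property 3. So $X\mapsto[X,\mathcal BI]$ is a positive functional with $|[X,\mathcal BI]|\lesssim\|X\|_1$. Property 2 now gives (b). By property 1, for $x$ near $x_0$,
$$[\mathcal Ax^{\otimes N},\mathcal BI]-[x_0^{\otimes N},\mathcal BI]$$
is exponentially small. If $\mathcal B=\mathrm{id}$, this is (a). Otherwise $x_0=\rho_j$, and (6.2) gives $|[x_0^{\otimes N},Y]|\lesssim\|G(Y)\|_1$. Then $[x_0^{\otimes N},\mathcal BI-I]$ is exponentially small by property 1 for $\mathcal R_N'$, and (a) follows.

*On $S_j$, when $s\in S_j$ and $j\ge1$.* Here $x_0=\rho_j$. We have $\mathcal A(\rho_j^{\otimes N})\lesssim\rho_j^{\otimes N}$, either trivially or by property 3. So $|[\mathcal A\rho_j^{\otimes N},Y]|\lesssim\|G(Y)\|_1$. Property 2 for $\mathcal R_N'$ gives (b). By property 1, for $y$ near $y_0$,
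$$[\mathcal A\rho_j^{\otimes N},\mathcal By^{\otimes N}]-[\mathcal A\rho_j^{\otimes N},y_0^{\otimes N}]$$
is exponentially small. If $\mathcal A=\mathrm{id}$, this is (a). Otherwise $y_0=I$, and $[\mathcal A\rho_j^{\otimes N}-\rho_j^{\otimes N},I]$ is exponentially small by (6.2) and property 1. ∎

We now glue these maps with a partition of unity. By Lemma 3.3, fix a channel $\mathcal T$ of some type $(L,1)$ with symbol $1$ and positive definite Choi matrix.

**Proposition 6.2.** *Let $\delta>0$ and $n=\lceil\delta N\rceil$. There are CP maps $\Phi_N$ of type $(N+Ln,\,N+n)$ such that $\sup_S|\widehat\Phi_N-1|$ is exponentially small.*

*Proof.* The map $\mathcal T$ lies in the interior of the CP cone. So it is a finite sum $\sum_a\mathcal T_a$ of CP maps that span all maps of type $(L,1)$. For $s=(x,y)\in S$, the vector $\pi(s)=(\widehat{\mathcal T}_a(s))_a$ is a probability distribution. It determines $x^{\otimes L}\otimes y$, and hence $s$. So $\pi$ is a homeomorphism of $S$ onto its image.

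For a word $w=(a_1,\dots,a_n)$, put $\mathcal T_w=\mathcal T_{a_1}\otimes\dots\otimes\mathcal T_{a_n}$. Then $\widehat{\mathcal T}_w(s)$ is the probability of $w$ under $\pi(s)^{\otimes n}$. Choose $e(w)\in S$ so that $\pi(e(w))$ is nearest to the empirical distribution of $w$. By Hoeffding's inequality and uniform continuity of $\pi^{-1}$, for each $t>0$ there is $\gamma(t)>0$ with
$$\sum_{w:\ \operatorname{dist}(e(w),s)\ge t}\widehat{\mathcal T}_w(s)\le Ce^{-\gamma(t)n}\qquad\text{for all }s\in S.\tag{6.3}$$

For each $s\in S$ make the following choices, in this order.

- Let $2t_s>0$ be the distance from $s$ to the union of those $S_i$ that do not contain $s$.
- Take $\Phi_N^s$ from Lemma 6.1, with parameter $\kappa_s<\delta\gamma(t_s)$.
- Choose $0<\varepsilon_s\le t_s$ such that (a) holds within distance $2\varepsilon_s$ of $s$.

Cover $S$ by finitely many of the open balls $B(s,\varepsilon_s)$. Call their centres $s_\alpha$, and write $t_\alpha,\kappa_\alpha,\varepsilon_\alpha$ for the associated parameters. Assign each word $w$ to an index $\alpha$ whose ball contains $e(w)$. Let $\mathcal P_\alpha$ be the sum of the $\mathcal T_w$ assigned to $\alpha$. Then $\sum_\alpha\widehat{\mathcal P}_\alpha=1$. Put
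$$\Phi_N=\sum_\alpha\Phi_N^{s_\alpha}\otimes\mathcal P_\alpha,\qquad\text{so that}\qquad\widehat\Phi_N-1=\sum_\alpha(\widehat\Phi_N^{s_\alpha}-1)\,\widehat{\mathcal P}_\alpha .$$

Fix $\alpha$ and $s\in S$, and consider the corresponding term at $s$.

- If $\operatorname{dist}(s,s_\alpha)<2\varepsilon_\alpha$, the term is exponentially small by (a).
- If $\operatorname{dist}(s,s_\alpha)\ge2\varepsilon_\alpha$ and some $S_i$ contains both points, its modulus is $\lesssim e^{-\gamma(\varepsilon_\alpha)\delta N}$, by (b) and (6.3).
- Otherwise $\operatorname{dist}(s,s_\alpha)\ge2t_\alpha$. Its modulus is then $\lesssim e^{(\kappa_\alpha-\delta\gamma(t_\alpha))N}$, by (c) and (6.3).

All three bounds are exponentially small. ∎

## 7. Removing the error

A symmetric operator that is small on product states need not have small norm. It does have small norm after we adjoin enough identity factors and symmetrize.

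**Lemma 7.1.** *For each $d$ and $\gamma>0$ there is an integer $C\geq1$ with the following property. Let $B\in\mathrm{Sym}^m(M_d)$ satisfy $|\operatorname{Tr}Bx^{\otimes m}|\le e^{-\gamma m}$ for all $x\in\mathcal S_d$. Then for $l\ge Cm$, the symmetrization $B'$ of $B\otimes I^{\otimes(l-m)}$ satisfies $\|B'\|\le r_l^2e^{-\gamma m/2}$.*

*Proof.* By homogeneity, the polynomial $P(x)=\operatorname{Tr}Bx^{\otimes m}$ is bounded by $e^{-\gamma m}$ on $\mathcal C=\{x\ge0:\operatorname{Tr}x\le1\}$. We claim that there is $C_1=C_1(d)$ with
$$|P(x+w)|\le e^{-\gamma m}\exp\big(C_1m\|w\|_1^{1/2}\big)\qquad(x\in\mathcal C,\ w\in M_d).\tag{7.1}$$

Fix an affine basis $z_0,\dots,z_{d^2}\in\mathcal C$ of the Hermitian matrices. Write $w=\sum w_iz_i$ with $w_i\in\mathbb C$, $\sum w_i=0$ and $|w_i|=O(\|w\|_1)$. The polynomial
$$(t_i)\mapsto P\Big(x+\sum_it_i(z_i-x)\Big)$$
is bounded by $e^{-\gamma m}$ when all $t_i\in[0,1/(d^2+1)]$. At $t_i=w_i$ it equals $P(x+w)$. By Bernstein's growth inequality, a polynomial of degree at most $m$ that is bounded by $1$ on $[0,1]$ is bounded at $t\in\mathbb C$ by
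$$\big(\sqrt{|t|}+\sqrt{1+|t|}\big)^{2m}\le e^{2m\sqrt{|t|}}.$$
Applying this in each variable proves (7.1).

By (3.2) it suffices to show that $|P(x)(\operatorname{Tr}x)^{l-m}|\le e^{-\gamma m/2}$ for $\|x\|_1\le1$. We may assume $\operatorname{Tr}x\ge0$.

If $\operatorname{Tr}x=1$, then $x$ is a state. By compactness there is therefore $t\in(0,1)$ such that $\operatorname{Tr}x\ge1-t$ implies $C_1\operatorname{dist}(x,\mathcal C)^{1/2}\le\gamma/2$, the distance being in trace norm. For such $x$, (7.1) gives the required bound.

For the remaining $x$, (7.1) gives the bound $e^{-\gamma m}e^{C_1m}(1-t)^{(C-1)m}$. This suffices when $C$ is large. ∎

**Lemma 7.2.** *Let $\Phi_N$ be maps of type $(n,m)$, where $n,m\geq N$ and $n,m=O(N)$. Suppose that $\sup_S|1-\widehat\Phi_N|$ is exponentially small. Then there are maps $F_N,T_N$ of a common type, with $O(N)$ inputs and outputs, and exponentially small $\eta_N>0$, such that*
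$$\widehat T_N=1,\qquad\widehat F_N=1-\widehat\Phi_N,\qquad\pm F_N\le\eta_NT_N .$$

*Proof.* Symmetrize $\Phi_N$ as in Lemma 3.2, and put $f=1-\widehat\Phi_N$. Define symmetric operators
$$B_0=I-\Phi_N^*(I),\qquad B_j=I-(\sigma_j^{-1/2})^{\otimes m}\,\Phi_N(\rho_j^{\otimes n})\,(\sigma_j^{-1/2})^{\otimes m}.$$
Then $f(x,I)=\operatorname{Tr}B_0x^{\otimes n}$. Also $f(\rho_j,y)=\operatorname{Tr}B_jz^{\otimes m}$, where $z=\sigma_j^{1/2}y^T\sigma_j^{1/2}$ ranges over all of $\mathcal S_{d'}$.

By Lemma 7.1 we can replace $B_0,\dots,B_k$ by Hermitian operators $B_0',\dots,B_k'$ on a common number $l=O(N)$ of copies. They represent $f$ in the same way, and $\|B_j'\|\le\eta_N/2$ with $\eta_N$ exponentially small. Put
$$A_0^\pm=I\pm B_0'/\eta_N,\qquad A_j^\pm=(\sigma_j^{1/2})^{\otimes l}(I\pm B_j'/\eta_N)(\sigma_j^{1/2})^{\otimes l}.$$
These operators are positive, and
$$\operatorname{Tr}A_0^\pm\rho_j^{\otimes l}=1\pm f(\rho_j,I)/\eta_N=\operatorname{Tr}A_j^\pm .$$

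The states $A_j^\pm/\operatorname{Tr}A_j^\pm$ dominate $\frac13\sigma_j^{\otimes l}$. By Lemma 3.3, there are channels $\Psi^\pm$ that produce them from $\rho_j^{\otimes L'l}$, with $L'$ independent of $N$. The CP maps
$$F^\pm(X\otimes X')=\operatorname{Tr}(A_0^\pm X)\,\Psi^\pm(X')$$
have symbols $1\pm f/\eta_N$. Take $T_N=\frac12(F^++F^-)$ and $F_N=\frac12\eta_N(F^+-F^-)$. ∎

**Proof of Theorem 3.1.** We use the following construction twice.

Let $\Phi,\Lambda,\Theta$ be maps of the same type, depending on $N$. Assume that $\Phi$ is CP and satisfies the hypotheses of Lemma 7.2, that $\widehat\Lambda=1$, and that $\pm\Lambda\le\Theta$. Take $F,T,\eta$ from Lemma 7.2. For a fixed integer $p\ge1$ define
$$\Lambda'=\Phi^{\otimes p}\otimes T+\sum_{i=0}^{p-1}\Phi^{\otimes i}\otimes\Lambda^{\otimes(p-i)}\otimes F,\qquad E=\eta\sum_{i=0}^{p-1}\Phi^{\otimes i}\otimes\Theta^{\otimes(p-i)}\otimes T.$$
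Then
$$\widehat{\Lambda'}=\widehat\Phi^{\,p}+(1-\widehat\Phi)\sum_{i=0}^{p-1}\widehat\Phi^{\,i}=1,\qquad\pm(\Lambda'-\Phi^{\otimes p}\otimes T)\le E.\tag{7.2}$$
The map $T$ has $O(N)$ inputs and does not depend on $p$, while $\Phi$ has at least $N$ outputs. So, given $\delta>0$, we can fix $p$ such that the ratio of inputs to outputs for $\Lambda'$ exceeds that for $\Phi$ by at most $\delta$, for all large $N$.

*First use.* Fix $\delta>0$ and put $n=\lceil\delta N\rceil$. Take $\Phi=\Phi_N$ from Proposition 6.2. Take $\Lambda=\Lambda_N\otimes\mathcal T^{\otimes n}$ and $\Theta=\Theta_N\otimes\mathcal T^{\otimes n}$, with $\Lambda_N,\Theta_N$ from Proposition 4.2.

Since $\widehat\Theta\lesssim1$, $p$ is fixed and $\eta$ is exponentially small, $\widehat E$ is exponentially small. Put $\Phi'=\Phi^{\otimes p}\otimes T+E$. This map is CP, and its symbol is exponentially close to $1$. By (7.2), $\pm\Lambda'\le\Phi'$.

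*Second use.* Apply the construction to $(\Phi',\Lambda',\Phi')$ in place of $(\Phi,\Lambda,\Theta)$. Call the new data $T',\eta',p'$ and the new map $\Lambda''$. All terms in the sum defining the new $E$ are equal. So (7.2) gives
$$\widehat{\Lambda''}=1,\qquad\Lambda''\ge(1-p'\eta')\,\Phi'^{\otimes p'}\otimes T'.$$
For large $N$ we have $p'\eta'\le1$, so $\Lambda''$ is CP.

The ratio of inputs to outputs for $\Lambda''$ is at most $1+(L+2)\delta+o(1)$. The constant $L$ does not depend on $\delta$. By Lemma 3.2, letting $\delta\to0$ gives $R(\rho\to\sigma)\ge1$. ∎

## 8. Proofs of Theorems A and B

**Proof of Theorem A.** By Proposition 2.2 the $D_{c,j}$ are divergences. Hence $R(\rho\to\sigma)$ is at most the stated infimum.

Conversely, let $a,b$ be positive integers with $b/a$ below the infimum. Then $D_{c,j}(\rho^{\otimes a})\ge D_{c,j}(\sigma^{\otimes b})$ for all $c$ and $j$. Theorem 3.1 gives $R(\rho^{\otimes a}\to\sigma^{\otimes b})\ge1$. So $R(\rho\to\sigma)\ge b/a$. ∎

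**Proof of Theorem B.** The passage from a conversion theorem to an integral representation follows [15, 11].

By Lemma 3.3, for each $\rho$ there is $L_\rho$ with $u^{\otimes L_\rho}\succeq\rho$. So $0\le D(\rho)\le L_\rho D(u)$ for every divergence $D$. In particular, a divergence that vanishes at $u$ vanishes identically. By Tychonoff's theorem, $\mathcal D$ is compact. Its elements are divergences, and so are their mixtures.

Conversely, let $D$ be a divergence. Define $e_\rho\in C(\mathcal D)$ by $e_\rho(\Delta)=\Delta(\rho)$. If $e_\rho\ge e_\sigma$, then $R(\rho\to\sigma)\ge1$ by Theorem A, and so $D(\rho)\ge D(\sigma)$. Since $e_{\rho\otimes\sigma}=e_\rho+e_\sigma$, the rule
$$\frac{e_\rho-e_\sigma}n\longmapsto\frac{D(\rho)-D(\sigma)}n$$
is a well-defined positive $\mathbb Q$-linear functional. Its domain is a $\mathbb Q$-subspace of $C(\mathcal D)$ containing $1=e_u$.

By positivity, this functional has norm $D(u)$. Extend it by continuity, and then by Hahn–Banach, to $C(\mathcal D)$ with the same norm. The norm of the extension equals its value at $1$, so the extension is positive. The Riesz theorem gives $\mu$.

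Finally, suppose that $e_\rho>e_\sigma$ on $\mathcal D$. By compactness and Theorem A, $R(\rho\to\sigma)>1$. So $\rho^{\otimes a}\succeq\sigma^{\otimes b}$ for some $b>a$. For large $n$ we have $\lfloor n/a\rfloor b\ge n$. Discarding copies gives $\rho^{\otimes n}\succeq\sigma^{\otimes n}$. ∎

## 9. Proof of Theorem C

**The divergence.** Put $Z=\rho_1^{-1/2}\rho_2\rho_1^{-1/2}$. For $0\le\varepsilon\le1$, let $G_\varepsilon=\rho_1^{1/2}Z^\varepsilon\rho_1^{1/2}$ be the weighted geometric mean. It is multiplicative under tensor products. By Ando's inequality [1], $\Phi(G_\varepsilon(\rho))\le G_\varepsilon(\sigma)$ for every channel $\Phi$ taking $\rho$ to $\sigma$.

Identify the disc conformally with the strip $0<\operatorname{Re}z<1$, with the centre going to $1/2$. Let $\mathrm m$ be harmonic measure at $1/2$. Fix a bounded interval $J\subset\mathbb R$. Put $G(t)=G_\varepsilon$ for $t\in J$, and $G(t)=\rho_1$ otherwise. Interpolate the norms
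$$\|G(t)^{-1/2}X\|_2\ \text{ at }z=it,\qquad\|X\rho_2^{-1/2}\|_2\ \text{ at }z=1+it.$$
Let $Q_\varepsilon(\rho)$ be the squared dual norm of $I$. The proof of Proposition 2.2, together with Ando's inequality, shows that $\Delta=-\log Q_\varepsilon$ is a divergence.

**First variation.** Apply Lemma 2.1 and transpose $g$. It shows that $Q_\varepsilon$ is the infimum, over $g\in H^\infty$ with $g(1/2)=I$, of the quadratic form
$$q_\varepsilon(g)=\int_{\operatorname{Re}z=0}\operatorname{Tr}[gGg^*]\,d\mathrm m+\int_{\operatorname{Re}z=1}\operatorname{Tr}[g^*\rho_2g]\,d\mathrm m .$$
Example 2.3 with $a=b=1/2$ gives $Q_0=\operatorname{Tr}\rho_1^{1/2}\rho_2^{1/2}$. This value is attained at
$$g_0(z)=\rho_2^{1/4-z/2}\rho_1^{z/2-1/4}.$$

Therefore $g_0$ is $q_0$-orthogonal to every $h\in H^\infty$ with $h(1/2)=0$. Moreover, $|q_\varepsilon-q_0|\le C\varepsilon q_0$. For small $\varepsilon$ it follows that
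$$q_\varepsilon(g_0+h)\ge q_\varepsilon(g_0)-C'\varepsilon\,q_0(h)^{1/2}+\tfrac12q_0(h).$$
So $Q_\varepsilon=q_\varepsilon(g_0)+O(\varepsilon^2)$. That is,
$$Q_\varepsilon(\rho)=Q_0+\varepsilon\int_J\psi(t)\,d\mathrm m(it)+O(\varepsilon^2),\qquad\psi(t)=\operatorname{Tr}\big[\rho_2^{1/2}\rho_1^{1/4+it/2}(\log Z)\rho_1^{1/4-it/2}\big].$$

Replacing $\rho$ by $\rho^T$ leaves $Q_0$ unchanged and replaces $\psi(t)$ by $\psi(-t)$. Suppose that $\psi$ is not even. Choose $J$ on which $\psi(t)>\psi(-t)$. Then $\Delta(\rho)<\Delta(\rho^T)$ for small $\varepsilon>0$.

**An experiment for which $\psi$ is not even.** Rescaling $\rho_1$ and $\rho_2$ changes $\psi$ only by a positive factor and an additive constant. So we may ignore normalization. Take $\rho_1=s^2$ and $\rho_2=(s+\eta H)^2$, where $\eta>0$ is small and
$$s=\operatorname{diag}(5,2,1),\qquad H=\begin{pmatrix}0&i&1\\-i&0&1\\1&1&0\end{pmatrix}.$$
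Then
$$\psi(t)=\sum_{a,b}(s_as_b)^{1/2}(s_a/s_b)^{it}(\log Z)_{ab}\,(s+\eta H)_{ba}.$$
The frequencies $\pm\log(5/2)$ come only from $(a,b)=(1,2)$ and $(2,1)$. Their coefficients are complex conjugates. So if $\psi$ were even, $(\log Z)_{12}H_{21}$ would be real.

However, $Z=I+\eta(Hs^{-1}+s^{-1}H)+\eta^2s^{-1}H^2s^{-1}$. Hence
$$(\log Z)_{12}=\tfrac{7i}{10}\eta+\Big(\tfrac1{10}-\tfrac12\cdot\tfrac65\cdot\tfrac32\Big)\eta^2+O(\eta^3)=\tfrac{7i}{10}\eta-\tfrac45\eta^2+O(\eta^3).$$
Since $H_{21}=-i$, the product $(\log Z)_{12}H_{21}$ is not real for small $\eta$. So $\psi$ is not even.

We conclude that $R(\rho\to\rho^T)\le\Delta(\rho)/\Delta(\rho^T)<1$. Finally, $X\mapsto\Phi(X^T)^T$ is a channel whenever $\Phi$ is. So the rates in the two directions are equal. ∎
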